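\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Anti self-dual Poincar\'e-Einstein handlebodies]
{Anti self-dual Poincar\'e-Einstein metrics on four-dimensional handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\e{\varepsilon}
\newcommand\ol{\overline}
\newcommand\cE{\mathcal{E}}
\newcommand\Tw{\mathrm{Tw}}
\newcommand\vol{\mathrm{vol}}
\newcommand\dist{\mathrm{dist}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the class of compact 4-manifolds whose interiors carry anti self-dual Poincar\'e-Einstein metrics is closed under attaching 1-handles, and under attaching 2-handles along an arbitrary link with sufficiently negative framings. No symmetry or non-degeneracy is assumed. Every finite 2-complex, together with every symmetric bilinear form on its second homology, occurs as the homotopy type and the intersection form of such a manifold. The conformal infinities are real analytic, so we also obtain global hyperk\"ahler ambient metrics over twistor domains with any finitely presented fundamental group.
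\end{abstract}
\maketitle

\section{Introduction}
Let $\ol X$ be a compact oriented 4-manifold without closed components, with interior $X$ and boundary $\Sigma$. A Poincar\'e-Einstein metric is a Riemannian metric $g$ on $X$ such that ${\rm Ric}(g)=-3g$ and $\sigma^2g$ extends to a smooth metric on $\ol X$, where $\sigma$ is a defining function of $\Sigma$. Such a metric is complete and induces a conformal structure on $\Sigma$, its conformal infinity (\cite{FG}). We are concerned with the anti self-dual case $W^+=0$, which is the four-dimensional case of negative quaternionic K\"ahler geometry.

Near the boundary these metrics are well understood. By a theorem of LeBrun \cite{L1}, each real analytic conformal structure on an oriented 3-manifold is induced by an anti self-dual Einstein metric on a collar. Marugame \cite{Ma} used this collar to construct a hyperk\"ahler ambient metric for the twistor CR manifold of $\Sigma$, together with a Lorentzian K\"ahler-Einstein metric of Cheng--Yau type on the adjacent part of the twistor space.

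The global problem is to decide which compact manifolds $\ol X$ carry such metrics. Convex cocompact hyperbolic manifolds do. On the ball there are the metrics of Pedersen \cite{Pe} and Hitchin \cite{H}, and the infinite dimensional families of LeBrun \cite{L2} and Biquard \cite{Bi}. Calderbank and Singer \cite{CS} found toric examples on linear plumbings of spheres with self-intersections at most $-3$; see also the recent work of Li and Liu \cite{LL} on conformally K\"ahler metrics with a circle action. To our knowledge, every manifold previously known to carry such a metric admits either a hyperbolic structure or a circle action.

One difficulty is that the conformal infinity cannot be prescribed. For the Einstein equation alone, the Dirichlet problem is Fredholm. This underlies the existence results in \cite{GL, An, CG, MWYZ} and the boundary connected sums of Mazzeo and Pacard \cite{MP}. Anti self-duality imposes infinitely many further conditions on the boundary value, already near the hyperbolic ball (\cite{Bi}).

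In this paper we construct anti self-dual Poincar\'e-Einstein metrics handle by handle. We call such a metric {\it analytic} if, in a suitable real analytic structure on an enlargement of $\ol X$, it is locally of the form $\sigma^{-2}\ol g$ with $\sigma$ and $\ol g$ real analytic across $\Sigma$. For a link $L\subset\Sigma$ with a framing $\varphi$, we write $\ol X(L,\varphi)$ for the result of attaching 2-handles along $(L,\varphi)$. Framings are compared component by component.

\begin{theorem}\label{main}
Let $(X,g)$ be an anti self-dual Poincar\'e-Einstein $4$-manifold, not necessarily connected.
\begin{enumerate}[{\rm(1)}]
\item Every oriented manifold obtained by attaching a $1$-handle to $\ol X$ admits an analytic anti self-dual Poincar\'e-Einstein metric.
\item Every link $L\subset\Sigma$ has a framing $\varphi_0$ such that $\ol X(L,\varphi)$ admits an analytic anti self-dual Poincar\'e-Einstein metric for all $\varphi\le\varphi_0$.
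\end{enumerate}
Given a compact set $\Omega\subset X$, an integer $k$ and $\e>0$, the new metric can be taken $\e$-close to $g$ in $C^k(\Omega)$. In {\rm(2)}, $\varphi_0$ then depends on these data.
\end{theorem}

Starting from the hyperbolic ball, we see that every oriented handlebody without 3- and 4-handles carries such a metric once its framings are lowered enough. In particular, all sufficiently negative integral surgeries on any link in $S^3$ bound simply connected anti self-dual Poincar\'e-Einstein manifolds. The statement is parallel to the construction of Stein surfaces by Eliashberg \cite{E} and Gompf \cite{Go}.

Our estimate for $\varphi_0$ is quantitative (Theorem \ref{quantitative}). It allows us to keep any given framing, at the price of knotting the attaching circles. For a knot $J\subset S^3$, let $L\#J$ be obtained by tying a local copy of $J$ into each component of $L$. Framings are carried over by using the zero framing of $J$.

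\begin{theorem}\label{knotting}
There is a sequence of knots $J_m\subset S^3$ with the following property. For any $(X,g)$ as above and any framed link $(L,\varphi)$ in $\Sigma$, the manifold $\ol X(L\#J_m,\varphi)$ admits an analytic anti self-dual Poincar\'e-Einstein metric for all large $m$.
\end{theorem}

\begin{theorem}\label{realization}
Let $Z$ be a finite connected CW complex of dimension at most $2$, and $Q$ an integral symmetric bilinear form on $H_2(Z;\mathbb Z)$. Then there exist an analytic anti self-dual Poincar\'e-Einstein $4$-manifold $X$ and a homotopy equivalence $X\simeq Z$ which takes the intersection form of $X$ to $Q$.
\end{theorem}

Thus every finitely presented group occurs as $\pi_1(X)$. For simply connected manifolds with connected boundary, which are homotopy equivalent to wedges of 2-spheres, the existence of the metric restricts neither the homotopy type nor the intersection form. The corresponding flexibility of Stein domains was shown by Akbulut and Yasui \cite{AY}. In \S\ref{consequences} we also obtain infinitely many contractible examples, complete anti self-dual Einstein 4-manifolds with any countable fundamental group, and global versions of the metrics of \cite{Ma}.

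The proofs rest on a general perturbation result, Theorem \ref{stability}. We use the description of anti self-dual Einstein metrics by $\mathrm{SO}(3)$-connections from \cite{CJD, Fi}. The connection has a simple pole along $\Sigma$ (compare \cite{FHKS}). After the pole is cleared, the equation is still divisible by $\sigma$, and the quotient is an underdetermined elliptic system which is regular across $\Sigma$. This is a counterpart of the extension of the holomorphic contact form across the twistor CR manifold in \cite{Ma}. The Runge argument of Lax \cite{La} and Malgrange \cite{Mal} then moves errors to the other side of $\Sigma$, where they do no harm. The resulting estimates do not depend on the size of the manifold. We can therefore use very long handles, along which a member of the Page--Pope family \cite{PP} varies slowly.

We do not determine the best possible $\varphi_0$, and we do not treat 3-handles. The sign in Theorem \ref{main} agrees with the inequality $\chi(S)+S\cdot S<0$, which Fine and Panov \cite{FP} proved for closed oriented embedded minimal surfaces $S$ in these manifolds.

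\medskip

The paper is arranged as follows. In \S\ref{equation} we derive the regular form of the equation, and in \S\ref{perturbation} we prove the perturbation theorem. The model metrics are described in \S\ref{models}, and the handles are attached in \S\ref{handles}. Theorems \ref{knotting} and \ref{realization} are proved in \S\ref{topology}.

\medskip

{\it Notation}: We orient $\Sigma$ with the outward normal first. Adding a right-handed twist raises a framing by one, so the $n$-framed unknot in $\partial B^4$ gives the disc bundle of Euler number $n$. We write $\|\cdot\|_k$ for the H\"older norm $C^{k,1/2}$, defined as a supremum over balls of a fixed small radius.

\section{The anti self-dual Einstein equation}\label{equation}

\subsection{Definite connections}
Let $E$ be an oriented Euclidean vector bundle of rank 3 over an oriented 4-manifold $Y$. We identify $\mathfrak{so}(E)$ with $E$. In an oriented orthonormal frame, a metric connection $A$ has curvature
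\[
F^1=dA^1+A^2\wedge A^3\quad\text{and cyclic permutations.}
\]
For $E$-valued 2-forms $S,T$, we denote by $(S\wedge T)_0\in S^2_0E\otimes\Lambda^4$ the symmetric trace-free part of the matrix $(S^i\wedge T^j)$.

An $E$-valued 2-form $G$ is {\it definite} if the matrix $(G^i\wedge G^j)$ is positive definite. There is then a unique conformal structure for which the $G^i$ span $\Lambda^+$. If also $(G\wedge G)_0=0$, this conformal structure contains a unique metric $g_G$ with
\[
G^i\wedge G^j=2\delta^{ij}\vol_{g_G}.
\]
We have $g_{\lambda G}=\lambda g_G$ for positive functions $\lambda$.

\begin{prop}[\cite{CJD, Fi}]\label{connection}
If the curvature $F$ of $A$ is definite and $(F\wedge F)_0=0$, then $g_F$ is anti self-dual and Einstein with scalar curvature $\pm12$.

Conversely, let $g$ be anti self-dual with ${\rm Ric}(g)=-3g$, and let $A$ be the Levi-Civita connection on $E=\Lambda^+$. Then, for one of the two natural orientations of $\Lambda^+$, the curvature $F$ is the tautological $\Lambda^+$-valued $2$-form $\omega_g$, normalized by $\omega^i_g\wedge\omega^j_g=2\delta^{ij}\vol_g$.
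\end{prop}

We always give $\Lambda^+$ this orientation. If $g_F=\sigma^{-2}\ol g$ is conformally compact, then its sectional curvatures tend to $-|d\sigma|^2_{\ol g}$ at the boundary, so its scalar curvature is $-12$.

\subsection{Connections with a pole}
Fix a function $\sigma$ on $Y$ having $0$ as a regular value, and a smooth metric connection $A_0$ on $E$ with curvature $F_0$ and exterior covariant derivative $d_0$. For an $E$-valued 1-form $B$ on $Y$, consider the connection
\[
A=A_0+\sigma^{-1}B
\]
on $\{\sigma\ne0\}$. The form $G(B):=\sigma^2F$ extends to $Y$, since
\[
G(B)=H+\sigma S,\qquad H^1=-d\sigma\wedge B^1+B^2\wedge B^3,\qquad S=d_0B+\sigma F_0,
\]
with $H^2,H^3$ given by cyclic permutations. For every $B$ we have
\[
H^i\wedge H^j=-2\delta^{ij}\,d\sigma\wedge B^1\wedge B^2\wedge B^3,
\]
so $(H\wedge H)_0=0$. Consequently,
\begin{equation}\label{def-E}
\bigl(G(B)\wedge G(B)\bigr)_0=\sigma\,\cE(B),\qquad \cE(B):=2(H\wedge S)_0+\sigma(S\wedge S)_0.
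\end{equation}
The expression $\cE(B)$ is a polynomial in $B$ and $d_0B$ whose coefficients are smooth on all of $Y$. If $G(B)$ is definite and $\cE(B)=0$, then $g_{G(B)}$ is a metric on $Y$, and $\sigma^{-2}g_{G(B)}$ is anti self-dual and Einstein by Proposition \ref{connection}.

Every metric $\ol g$ on $Y$ provides such data. We take $E=\Lambda^+$ and let $A_0$ be the Levi-Civita connection of $\ol g$. After rescaling orthonormal frames by $\sigma$, the Levi-Civita connection of $\sigma^{-2}\ol g$ is $A_0+\sigma^{-1}B$, where $B$ is obtained from $d\sigma$ by a parallel bundle map. We call $B$ the form {\it associated with} $(\ol g,\sigma)$. If $\sigma^{-2}\ol g$ is anti self-dual with Einstein constant $-3$ on $\{\sigma>0\}$, then
\begin{equation}\label{exact}
G(B)=\omega_{\ol g},\qquad \cE(B)=0\qquad\text{on }\{\sigma\ge0\}.
\end{equation}

\subsection{The linearized operator}
Let $D$ be the linearization of $\cE$ at a smooth form $B$ for which $G=G(B)$ is definite. We define the formal adjoint $D^*$ by using a metric in the conformal class determined by $G$.

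\begin{lem}\label{elliptic}
The operator $DD^*$ is elliptic on $Y$. If $Y$ is connected, a distributional solution of $D^*\psi=0$ which vanishes on a non-empty open set vanishes identically.
\end{lem}
\begin{proof}
By \eqref{def-E}, we have $D\beta=2(G\wedge d_0\beta)_0$ plus smooth terms of order zero. Hence, up to sign, the symbol of $D^*$ at a covector $\xi$ sends $\psi\in S^2_0E$ to the triple of 1-forms $2*(\xi\wedge\sum_i\psi_{ij}G^i)$, $j=1,2,3$. A self-dual form $\gamma$ satisfies $|\xi\wedge\gamma|^2=\frac12|\xi|^2|\gamma|^2$. The squared norm of the triple is therefore
\[
2|\xi|^2\sum_j\Bigl|\sum_i\psi_{ij}G^i\Bigr|^2=|\xi|^2\langle T\psi,\psi\rangle,
\]
where $T$ is positive definite and independent of $\xi$. Thus $T^{-1}DD^*$ has the scalar principal symbol $|\xi|^2$. The second assertion follows from elliptic regularity and Aronszajn's unique continuation theorem \cite{Ar}.
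\end{proof}

\subsection{Regularity}
We will solve the equation with finite differentiability, and then apply the following standard argument.

\begin{lem}\label{regularity}
Let $\ol g$ be a $C^{k,1/2}$ metric on $Y$, $k\ge5$, such that $\sigma^{-2}\ol g$ is anti self-dual and Einstein on $\{\sigma\neq0\}$. Then $Y$ has a real analytic atlas, $C^{k+1}$-compatible with the given one, in which locally $\sigma^{-2}\ol g=\hat\sigma^{-2}\hat g$ with $\hat\sigma$ and $\hat g$ real analytic.
\end{lem}
\begin{proof}
By continuity, $W^+(\ol g)=0$ on $Y$. Locally, a positive solution of the conformal Laplace equation gives a scalar-flat metric $\hat g=e^{2\Upsilon}\ol g$; put $\hat\sigma=e^\Upsilon\sigma$. An anti self-dual metric is Bach-flat. For scalar-flat metrics in harmonic coordinates this is an analytic elliptic system, so $\hat g$ is analytic in these coordinates. Two choices of $\hat g$ differ by the square of a harmonic function, so the transition maps are analytic. Finally, the Einstein equation says that the trace-free part of $\hat\nabla^2\hat\sigma+\frac12{\rm Ric}(\hat g)\hat\sigma$ vanishes. This holds on $\{\sigma=0\}$ by continuity. It is an analytic linear equation with injective symbol, so $\hat\sigma$ is analytic.
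\end{proof}

\section{The perturbation theorem}\label{perturbation}

\subsection{Uniform sequences}
Let $(\ol X_j,\ol g_j)$ be compact oriented Riemannian 4-manifolds with boundaries $\Sigma_j$ and defining functions $\sigma_j\ge0$, and put $g_j=\sigma_j^{-2}\ol g_j$. We consider the following conditions, in which all constants are independent of $j$.
\begin{enumerate}
\item[(U1)] The manifolds $(\ol X_j,\ol g_j)$ have uniformly bounded geometry, and $\sigma_j$ and its covariant derivatives of each order are uniformly bounded.
\item[(U2)] $\dist_{\ol g_j}(p,\Sigma_j)\le C\sigma_j(p)$ for all $p\in\ol X_j$.
\item[(U3)] For each $t>0$, the tensors ${\rm Ric}(g_j)+3g_j$ and $W^+(g_j)$ tend to zero uniformly on $\{\sigma_j\ge t\}$.
\end{enumerate}
Bounded geometry is meant in the usual sense for manifolds with boundary (\cite{Sc}). Thus every ball of some fixed radius lies in an interior or boundary chart in which the metric, its inverse and their derivatives of each order are uniformly bounded. By (U1) and (U2), every point is within a bounded distance of $\Sigma_j$. There is no bound on the diameter, the volume or the topology.

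\begin{theorem}\label{stability}
Assume {\rm(U1)--(U3)} and fix $k\ge5$. Then, for all large $j$, there is an analytic anti self-dual Poincar\'e-Einstein metric $g_j'$ on $X_j$, and $\sigma_j^2g_j'-\ol g_j$ tends to zero in $C^k(\ol X_j,\ol g_j)$.
\end{theorem}

We begin by enlarging the manifolds. Let $u$ be the distance from $\Sigma_j$. Using a smooth reflection operator in normal coordinates, we extend $\ol g_j$ and $\sigma_j$ to
\[
Y_j=\ol X_j\cup\bigl(\Sigma_j\times(-10c,0]_u\bigr),
\]
keeping uniform bounds on all derivatives. Here $c>0$ is small and independent of $j$, and $u$ is the signed distance. By (U2), $\partial_u\sigma_j$ has a uniform positive lower bound on $\Sigma_j$, so we may assume that $\sigma_j<0$ on $Y_j\setminus\ol X_j$.

Let $B_j$ be associated with $(\ol g_j,\sigma_j)$. Then
\begin{equation}\label{small}
G(B_j)-\omega_{\ol g_j}\longrightarrow0,\qquad \cE(B_j)\longrightarrow0\qquad\text{in }C^l(\ol X_j)\text{ for every }l.
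\end{equation}
Indeed, in charts around any sequence of points of $\ol X_j$, a subsequence of $(\ol g_j,\sigma_j)$ converges smoothly. The limit of $\sigma_j$ is positive away from the boundary by (U2). By (U3), the limit satisfies \eqref{exact}, and this proves \eqref{small}.

After decreasing $c$ and discarding finitely many $j$, the forms $G(B_j)$ are uniformly definite on $Y_j$. By continuity we can choose $t_j\in(0,c/8)$ so small that both quantities in \eqref{small} tend to zero in $C^{k+1}(X'_j)$, where
\[
X'_j:=\{u\ge-t_j\}.
\]
We will solve the equation on $X'_j$. Let $D_j$ be the linearization of $\cE$ at $B_j$.

\subsection{The linearized equation}
For $p\in\ol X_j$, take a shortest path from $p$ to $\Sigma_j$ and continue it in the normal direction until $u=-3c$. Let $U_p\subset Y_j$ be the open $2c$-neighborhood of this path. The sets $U_p$ are connected and have uniformly bounded diameter.

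\begin{lem}\label{runge}
For each $\e>0$ there is a constant $C_\e$, independent of $j$ and $p$, with the following property. For every $C^{k,1/2}$ section $f$ of $S^2_0E\otimes\Lambda^4$ supported in the ball of radius $c$ about $p$, there is an $E$-valued $1$-form $\beta$, compactly supported in $U_p$, such that
\[
\|\beta\|_{k+1}\le C_\e\|f\|_k,\qquad \|D_j\beta-f\|_k\le\e\|f\|_k\quad\text{on }\{u\ge-c\}.
\]
\end{lem}
\begin{proof}
Otherwise there are $j_\nu$, $p_\nu$ and $f_\nu$ with $\|f_\nu\|_k=1$ for which no $\beta$ of norm at most $\nu$ satisfies the second inequality. Each $U_{p_\nu}$ is covered by a bounded number of uniform charts. After passing to a subsequence, these sets converge, smoothly on compact subsets and together with all the data, to a connected manifold $U$ with a base point $p$. The limit form $G$ is definite, so Lemma \ref{elliptic} applies to the limit operator $D$. The open set $O=\{u<-2c\}\subset U$ is non-empty.

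Let $\mathcal B$ be the set of sections $f$ on $U$ with $\|f\|_k\le2$ which are supported in the closed ball of radius $3c/2$ about $p$. Take a properly supported parametrix $P$ with $DD^*P=1+R$, where $R$ is smoothing. For $f\in\mathcal B$, the sections $D^*Pf$ and $Rf$ are supported in a fixed compact set. The former are bounded in $C^{k+1,1/2}$, and the latter form a precompact subset of $C^{k+1}$.

The space
\[
D\bigl(C_c^\infty(U)\bigr)+C^\infty_c(O)
\]
is dense in the space of test sections on $U$. In fact, a distribution which annihilates it solves $D^*\psi=0$ and vanishes on $O$. It is zero by Lemma \ref{elliptic}, and the Hahn--Banach theorem applies. Therefore, given $\e'>0$, there are finitely many $\beta_i\in C^\infty_c(U)$ and $e_i\in C^\infty_c(O)$ such that every $Rf$ with $f\in\mathcal B$ is within $\e'$ of some $D\beta_i+e_i$ in $C^{k+1}$.

Put $\beta=D^*Pf-\beta_i$. Then $D\beta-f+e_i$ has $C^{k+1}$ norm at most $\e'$, after changing the sign of $e_i$. The norm and the support of $\beta$ are bounded independently of $f\in\mathcal B$. We apply this to $f_\nu$ and transplant $\beta$ to $U_{p_\nu}$. On the fixed compact set containing the supports, the coefficients of $D_{j_\nu}$ converge smoothly to those of $D$, and the $e_i$ vanish on $\{u\ge-c\}$. For small $\e'$ and large $\nu$ this contradicts the choice of $f_\nu$.
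\end{proof}

\begin{prop}\label{inverse}
There is a constant $C$, independent of $j$, such that for every $f\in C^{k,1/2}(X'_j)$ the equation $D_j\beta=f$ has a solution on $X'_j$ with $\|\beta\|_{k+1}\le C\|f\|_k$.
\end{prop}
\begin{proof}
Extend $f$ by reflection to a section supported in $\{u>-c/4\}$. Take a maximal $c/4$-separated set of points $p\in\ol X_j$. A partition of unity with uniformly bounded derivatives gives $f=\sum f_p$, where $f_p$ is supported in the ball of radius $c$ about $p$ and $\|f_p\|_k\le C_1\|f\|_k$.

By bounded geometry and the bound on the diameters, each ball of radius $c$ meets at most $N$ of the sets $U_p$. The constants $C_1$ and $N$ do not depend on $j$, or on the number $\e$ in Lemma \ref{runge}. Apply that lemma to each $f_p$ with $\e=1/(2NC_1)$, and add the results. We obtain $\beta$ such that, on $X_j'$,
\[
\|\beta\|_{k+1}\le NC_1C_\e\|f\|_k,\qquad \|D_j\beta-f\|_k\le\tfrac12\|f\|_k.
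\]
We repeat this for the remainder $f-D_j\beta$ and sum the resulting geometric series.
\end{proof}

\subsection{Proof of Theorem \ref{stability}}
We work on $X'_j$ and write $\cE(B_j+\beta)=\cE(B_j)+D_j\beta+Q_j(\beta)$. By \eqref{def-E} and (U1),
\[
\|Q_j(\beta)-Q_j(\beta')\|_k\le C\bigl(\|\beta\|_{k+1}+\|\beta'\|_{k+1}\bigr)\|\beta-\beta'\|_{k+1}
\]
for $\beta,\beta'$ of norm at most one. Set $\beta_0=0$ and use Proposition \ref{inverse} to solve
\[
D_j(\beta_{n+1}-\beta_n)=-\cE(B_j+\beta_n).
\]
Then $\cE(B_j+\beta_{n+1})=Q_j(\beta_{n+1})-Q_j(\beta_n)$. If $\|\cE(B_j)\|_k$ is below a fixed threshold, induction shows that the error is at least halved at each step and that $\|\beta_n\|_{k+1}\le C\|\cE(B_j)\|_k$. Hence, for large $j$, the $\beta_n$ converge to a solution $\beta$ of $\cE(B_j+\beta)=0$, and $\|\beta\|_{k+1}\to0$ as $j\to\infty$.

The form $G(B_j+\beta)$ is close to $\omega_{\ol g_j}$. It is therefore definite, and it defines a metric $\ol g{}'_j$ on $X'_j$ with $\|\ol g{}'_j-\ol g_j\|_k\to0$. The metric $\sigma_j^{-2}\ol g{}'_j$ is anti self-dual with Einstein constant $-3$ on both sides of $\Sigma_j$, and it is analytic by Lemma \ref{regularity}. Finally, we approximate the identity of $\ol X_j$ in $C^{k+1}$ by a smooth diffeomorphism from the given smooth structure to the analytic one, and pull the metric back. This gives $g'_j$. \qed

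\section{Model metrics on disc bundles}\label{models}

\subsection{The metrics}
Let $(S,g_S)$ be an oriented surface with Gauss curvature $K>-2$. Let $N\to S$ be a hermitian line bundle with a unitary connection, written locally as $d+i\alpha$, such that
\begin{equation}\label{curvature}
d\alpha=(K+1)\vol_S.
\end{equation}
We give the total space its complex orientation. With a unitary fiber coordinate $w=ae^{i\psi}$, we put
\[
\eta=d\psi+\alpha,\qquad \mu=K+2,\qquad q=\sqrt{1+\mu a^2},\qquad b=1+\frac{q-1}{\mu},
\]
and define
\begin{equation}\label{model}
g_N=bq\,g_S+\frac{da^2+a^2b^2\eta^2}{bq}.
\end{equation}
We set $\sigma=(1+a^2)^{-1/2}$ and compactify each fiber to a closed hemisphere $S^2_+$ by $w\mapsto(\sigma,\sigma w)\in\mathbb R\times\mathbb C$.

\begin{prop}\label{model-prop}
The metric $\sigma^2g_N$ is smooth on the hemisphere bundle. In a local trivialization, its coefficients are smooth functions of $g_S$, $\alpha$, $K$ and the point of $S^2_+$. If $K$ is constant, then $g_N$ is anti self-dual and ${\rm Ric}(g_N)=-3g_N$.
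\end{prop}
\begin{proof}
Near $w=0$ we have
\[
da^2+a^2b^2\eta^2=|dw+i\alpha w|^2+\frac{b^2-1}{a^2}(a^2\eta)^2,
\]
and $b$, $q$, $(b^2-1)/a^2$ and $a^2\eta$ are smooth. Near the boundary, $s=1/a$ is a smooth defining function. The functions $\tilde q=sq=\sqrt{s^2+\mu}$ and $\tilde b=sb$ are smooth and positive there, and
\[
s^2g_N=\tilde b\tilde q\,g_S+\frac{ds^2+\tilde b^2\eta^2}{\tilde b\tilde q}.
\]
This proves the first two assertions.

Now let $K$ be constant. Take an oriented orthonormal coframe $e^1,e^2$ of $S$ and put $e=e^1+ie^2$. Then $de=-i\omega\wedge e$ and $d\omega=-K\vol_S$, where $\omega$ is the connection form. On $\{a>0\}$ define a connection by
\[
A^1+iA^2=ae,\qquad A^3=\omega+b\eta.
\]
We have $db=(a/q)da$. Also $a^2=(b-1)(q+1)$ and $q-1=\mu(b-1)$, which give $a^2-K+(K+1)b=bq$. Hence
\begin{align*}
F^1+iF^2&=d(ae)+iA^3\wedge ae=(da+iab\,\eta)\wedge e,\\
F^3&=dA^3+a^2\vol_S=\frac aq\,da\wedge\eta+bq\,\vol_S.
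\end{align*}
These are the standard self-dual forms of the oriented orthonormal coframe
\[
\frac{da}{\sqrt{bq}},\quad \frac{ab\,\eta}{\sqrt{bq}},\quad \sqrt{bq}\,e^1,\quad\sqrt{bq}\,e^2
\]
of $g_N$. Thus $(F\wedge F)_0=0$ and $g_F=g_N$, and Proposition \ref{connection} applies.
\end{proof}

For constant $K$, these are anti self-dual members of the family in \cite{PP}. When $g_S=(dt^2+d\rho^2)/\rho^2$ and $\alpha=0$, we have $K=-1$ and $b=q=1/\sigma$. The substitution
\begin{equation}\label{polar}
x=\rho\sigma,\qquad y=\rho\sigma w
\end{equation}
then turns \eqref{model} into the hyperbolic metric
\begin{equation}\label{hyperbolic}
g_N=\frac{dx^2+dt^2+|dy|^2}{x^2},\qquad \rho^2=x^2+|y|^2.
\end{equation}

\subsection{Discs with slowly varying curvature}
The core of each 2-handle will be one of the following discs. It is important for Theorem \ref{knotting} that the lower bound on $I$ is linear in $f_0$.

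\begin{lem}\label{cap}
For each small $\delta>0$ there is a constant $C(\delta)$ such that, for all $f_0\ge1$ and $I\ge C(\delta)f_0$, the closed disc $S$ has a metric with the following properties.
\begin{enumerate}[{\rm(1)}]
\item If $r$ is the distance from $\partial S$, the metric equals $dr^2+f_0^2e^{2r}d\theta^2$ for $0\le r\le1$, where $\theta\in\mathbb R/2\pi\mathbb Z$.
\item The geometry is bounded, $-3/2\le K\le1$, and $|\nabla^lK|\le C_l\delta$ for $l\ge1$, with constants independent of $\delta$, $f_0$ and $I$.
\item $\int_S(K+1)\vol_S=I$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T\ge0$. Define a continuous piecewise linear function $\lambda$ on $\mathbb R$ as follows. It equals $\log f_0+r$ for $r\le3/\delta$, and is then constant on an interval of length $T$. Next it has slope $-1$ until it reaches the value $1/\delta$, and afterwards it is constant.

Let $\log f$ be the convolution of $\lambda$ with $\delta\chi(\delta r)$, where $\chi\ge0$ is a fixed even bump function of integral one supported in $[-1,1]$. Then $f=f_0e^r$ for $r\le2/\delta$ and $f\ge1$ for $r\ge0$. Moreover, $f=e^{1/\delta}$ from distance $1/\delta$ beyond the last corner of $\lambda$. At that place we close up the metric $dr^2+f^2d\theta^2$. To do so, we fix once and for all a metric on a disc which is a cylinder of radius one near its boundary, and multiply its lengths by $e^{1/\delta}$.

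The function $\kappa=f'/f$ satisfies $|\kappa|\le1$ and $|\kappa^{(l)}|\le C_l\delta^l$, and $K=-\kappa'-\kappa^2$. On the last piece, the curvature and its derivatives are $O(e^{-2/\delta})$. Together with $f\ge1$, this gives (2).

For $T=0$ the area is at most a constant depending on $\delta$ times $f_0$, because $f\le e^{1/\delta}e^\lambda$. Hence the same holds for the integral in (3). By the Gauss--Bonnet theorem, this integral differs from the area by a constant independent of $T$. It is continuous in $T$ and tends to infinity with $T$, so it takes every value $I\ge C(\delta)f_0$.
\end{proof}

\section{Attaching handles}\label{handles}

\subsection{Rescaling near a subset of the boundary}\label{rescaling}
Let $(X,g)$ be as in Theorem \ref{main}, and fix a metric $h$ in its conformal infinity. We choose a defining function $x$ such that $\ol g=x^2g$ has the form $dx^2+h_x$ on a collar $\Sigma\times[0,x_0]$, with $h_0=h$ (\cite{GL}).

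A closed set $L\subset\Sigma$ is {\it $\kappa$-porous} if for every $z\in\Sigma$ and $0<s\le1$ there is $z'\in\Sigma$ with
\[
\dist_h(z,z')\le s,\qquad \dist_h(z',L)\ge\kappa s.
\]
Every finite set and every link is $\kappa$-porous for some $\kappa>0$. Let $\rho$ be a smooth function on $\ol X\setminus L$ such that
\begin{equation}\label{rho}
C^{-1}\rho\le\min\{1,\dist_{\ol g}(\cdot,L)\}\le C\rho,\qquad|\nabla^l\rho|_{\ol g}\le C_l\rho^{1-l}.
\end{equation}
Whitney's regularized distance provides such a function, with constants independent of $L$ (\cite[Chapter VI]{St}).

\begin{lem}\label{outer}
If $L$ is $\kappa$-porous, the pair $(\rho^{-2}\ol g,\,x/\rho)$ on $\ol X\setminus L$ satisfies the bounds in {\rm(U1)} and {\rm(U2)}. The constants depend only on $(\ol X,\ol g,x)$, on $\kappa$ and on the constants in \eqref{rho}.
\end{lem}
\begin{proof}
For (U1), take around each point $p$ a coordinate ball whose radius is a small fixed multiple of $\rho(p)$. Dilate it by $1/\rho(p)$, and use \eqref{rho} and $x\le C\rho$.

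For (U2), let $p=(z,x)$ lie in the collar. If $x/\rho(p)$ is small, then $\rho$ is comparable to $\rho(p)$ along the vertical segment from $p$ to $\Sigma$. This segment has length at most $Cx/\rho(p)$ in $\rho^{-2}\ol g$. Otherwise we only need a path of bounded length. Choose $z'$ by porosity with $s=x$, move horizontally to $(z',x)$, and then vertically to $(z',0)$. This path has $\ol g$-length at most $Cx$, and $\rho\ge\kappa x/C$ along it. Outside the collar, $x/\rho$ is bounded below, and every point is within a bounded distance of $\Sigma\times\{x_0\}$.
\end{proof}

The pair in Lemma \ref{outer} represents the same metric $g$, so (U3) holds trivially wherever we leave it unchanged.

\subsection{1-handles}
We prove Theorem \ref{main}\,(1). Let $L$ consist of the two points at which the handle is attached. Near each of them, $x$ and oriented normal coordinates for $h$ give half-space coordinates $\zeta\in\mathbb R^4_+$, and we take $\rho=|\zeta|$ there.

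On $\{\e\le\rho\le2\e\}$, the metric $\rho^{-2}\ol g$ differs from the cylindrical metric $\rho^{-2}|d\zeta|^2$ by $O(\e)$ in every $C^l$ norm of the latter. We interpolate between them with a fixed cut-off function of $\rho/\e$, and use the cylindrical metric for $\rho\le\e$. We then remove both sets $\{\rho\le\e/2\}$ and identify the two regions $\{\e/2<\rho<\e\}$. The identification is the inversion $\zeta\mapsto\e^2\zeta/(2|\zeta|^2)$, followed by the reflection of one boundary coordinate. It preserves the orientation, the cylindrical metric and the function $x/\rho$.

The result is $\ol X$ with an oriented 1-handle. As $\e\to0$, (U1) and (U2) hold by Lemma \ref{outer}. If a path used in that lemma reaches $\{\rho\le2\e\}$, we continue it to the boundary inside a hemisphere $\rho={\rm const}$. Condition (U3) holds since $|d\zeta|^2/x^2$ is hyperbolic. Theorem \ref{stability} gives the required metrics, and they converge to $g$ in $C^k$ on compact subsets of $X$. \qed

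\subsection{2-handles}
A family $\mathcal L$ of links in $(\Sigma,h)$ is {\it tame} if its members are $\kappa$-porous for a common $\kappa$, and the covariant derivatives of each order of their unit tangent vectors are uniformly bounded. A single link forms a tame family.

For a link $L$ with components $L_i$ of lengths $\ell_i$, let $\tau(L)$ be the minimum of $1$, the lengths $\ell_i$ and the normal injectivity radius of $L$. We represent a framing $\varphi$ by a unit normal field. Its {\it twist} $\Tw_i(\varphi)\in\mathbb R$ is $1/2\pi$ times its total right-handed rotation along $L_i$, measured by the normal connection. Raising the framing by one raises the twist by one. Hence the following theorem contains Theorem \ref{main}\,(2).

\begin{theorem}\label{quantitative}
For every tame family $\mathcal L$ there is a constant $C$ such that, if $L\in\mathcal L$ and
\begin{equation}\label{twist}
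\Tw_i(\varphi)\le-C\,\frac{\ell_i}{\tau(L)}\qquad\text{for all }i,
\end{equation}
then $\ol X(L,\varphi)$ admits an analytic anti self-dual Poincar\'e-Einstein metric. By increasing $C$, this metric can be made as close to $g$ as we wish in $C^k$ on a given compact subset of $X$.
\end{theorem}
\begin{proof}
We first construct an approximate solution depending on a small parameter $\delta$. Put $\tau=\tau(L)$ and $\e=\delta\tau$.

Near a component $L_i$ we use Fermi coordinates $(t,y)$ on $\Sigma$. Here $t\in\mathbb R/\ell_i\mathbb Z$ is arc length, and $y\in\mathbb C$ is the coordinate on the normal bundle in which $\varphi=1$. We choose it so that $(t,{\rm Re}\,y,{\rm Im}\,y)$ is positively oriented. The normal connection is $d+i\alpha_0$, with
\[
\int_{L_i}\alpha_0=2\pi\,\Tw_i(\varphi).
\]
For local estimates we use a parallel normal frame instead of $\varphi$. By tameness, the resulting charts have uniform bounds on $\{x^2+|y|^2\le(2c_0\tau)^2\}$ for a fixed small $c_0$. Patching with a cut-off function at the scale $c_0\tau$, we may assume that
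\[
\rho=\sqrt{x^2+|y|^2}\qquad\text{where this quantity is at most }c_0\tau,
\]
and that the constants in \eqref{rho} depend only on $\mathcal L$.

Set $f_0=\ell_i/(2\pi\e)$, which is at least $1$ for small $\delta$, and $I=-2\pi\,\Tw_i(\varphi)$. Suppose that \eqref{twist} holds with $C=C(\delta)/(4\pi^2\delta)$. Then $I\ge C(\delta)f_0$, and Lemma \ref{cap} provides a disc $S$. We continue its metric to $r\ge-1$ by the formula in Lemma \ref{cap}\,(1), and orient it by $dr\wedge d\theta$. With $\rho=\e e^{-r}$ and $t=\ell_i\theta/2\pi$, the metric on $-1\le r\le1$ becomes $(dt^2+d\rho^2)/\rho^2$.

The boundary of $S$ is oriented by $-\partial_\theta$, so
\[
\int_{\partial S}\alpha_0=-2\pi\,\Tw_i(\varphi)=\int_S(K+1)\vol_S.
\]
On $-1\le r\le1$, both $d\alpha_0$ and $K+1$ vanish. A compactly supported 2-form of integral zero on a disc has a compactly supported primitive. Hence there is a 1-form $\alpha$ on $S$ which satisfies \eqref{curvature} and equals $\alpha_0$ for $r\le1/2$. We obtain the metric $g_N$ on $S\times\mathbb C$, with the compactification $S\times S^2_+$.

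Remove $\{\rho<\e\}$ from $\ol X$, and glue in $S\times S^2_+$ by \eqref{polar}. This preserves the orientations, which are both given by $dt\wedge dx\wedge d\,{\rm Re}\,y\wedge d\,{\rm Im}\,y$. It also identifies $\sigma$ with $x/\rho$. The attaching region $\{\rho=\e\}$ projects by $(t,y)$ onto a tubular neighborhood of $L_i$, and the product structure of the handle corresponds to $\varphi$. After doing this for all components, we have the manifold $\ol X(L,\varphi)$.

By \eqref{hyperbolic}, on $\{\e\le\rho\le2\e\}$ and in a parallel normal frame we have
\[
\sigma^2g_N=\rho^{-2}\bigl(dx^2+dt^2+|dy|^2\bigr).
\]
The metric $\rho^{-2}\ol g$ differs from it by $O(\e)$ in every $C^l$ norm of $\sigma^2g_N$, uniformly in $\mathcal L$. We interpolate with a fixed cut-off function of $\rho/\e$. This completes the construction of the approximate solution.

Now take any sequence $\delta_j\to0$, and any links in $\mathcal L$ with framings satisfying \eqref{twist} for the corresponding constants. We check (U1)--(U3) for the approximate solutions.

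Outside the handles, (U1) follows from Lemma \ref{outer} and the preceding estimate. Over a ball of fixed small radius in $S$, \eqref{curvature} and Lemma \ref{cap}\,(2) show that $\alpha$ is uniformly bounded with all derivatives in the radial gauge. So (U1) holds on the handles by Proposition \ref{model-prop}.

On the handles and on $\{\e\le\rho\le2\e\}$, a meridian of the fiber $S^2_+$ joins any point to the boundary and has length at most $C\sigma$. Elsewhere we use the paths of Lemma \ref{outer}, and switch to such a meridian if the path reaches $\{\rho=2\e\}$. This proves (U2).

On $\{\rho\ge2\e\}$ the equations hold exactly, and on the interpolation regions every local limit is hyperbolic. On the handles, a local limit is a metric \eqref{model} over a limit of the discs. That limit surface has constant curvature by Lemma \ref{cap}\,(2), and \eqref{curvature} passes to the limit. Thus (U3) follows from Proposition \ref{model-prop}.

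By Theorem \ref{stability}, all but finitely many members of any such sequence can be perturbed to exact solutions with the required closeness to $g$. Hence there is a $\delta>0$ which works for all $L\in\mathcal L$ and all the framings allowed for this $\delta$, since otherwise we could choose a sequence consisting of failures.
\end{proof}

\section{The topology of anti self-dual Poincar\'e-Einstein manifolds}\label{topology}

\subsection{Knots with large writhe}
To prove Theorem \ref{knotting}, we need a tame family of knots whose zero framings have very negative twist compared with $\ell/\tau$. It is known that writhe can grow faster than the ratio of length to thickness (\cite{CKS}). Porosity is an additional requirement, and we meet it by using approximations to a solenoid.

Consider a fixed unknotted solid torus $\{(\theta,z)\in\mathbb R/2\pi\mathbb Z\times\mathbb C:|z|\le3\}$ in a 3-ball. We choose the coordinates so that the circles $z={\rm const}$ are unlinked from each other, and the circle $z=e^{i\theta}$ has linking number $+1$ with $z=0$. For $m\ge1$ put $n=4^m$, and let $J_m$ be the curve
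\[
\mathbb R/2\pi n\mathbb Z\ni t\longmapsto\bigl(t,\,e^{it}v(t)\bigr),\qquad v(t)=\sum_{k=1}^m3^{-k}e^{it/4^k}.
\]
Its derivatives of each order are bounded independently of $m$, its length is $O(4^m)$, and $|v|\le1/2$.

\begin{lem}\label{solenoid}
The curves $J_m$ form a tame family of knots with $\tau(J_m)\ge3^{-m}/C$. The framing $\partial/\partial\,{\rm Re}\,z$ has twist $O(4^m)$ and self-linking number at least $4^m(4^m-1)$.
\end{lem}
\begin{proof}
For $0<l<n$, let $k(l)$ be the least $k$ such that $4^k$ does not divide $l$. Then
\begin{equation}\label{difference}
v(t)-v(t+2\pi l)=\sum_{k=k(l)}^m3^{-k}e^{it/4^k}\bigl(1-e^{2\pi il/4^k}\bigr).
\end{equation}
The first term has modulus at least $\sqrt2\cdot3^{-k(l)}$. The remaining terms have total modulus at most $3^{-k(l)}-3^{-m}$. So the $n$ points of $J_m$ in each meridian disc are at least $\sqrt2\cdot3^{-m}$ apart. Since the strands are graphs with bounded derivatives, $J_m$ is embedded and $\tau(J_m)\ge3^{-m}/C$.

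Apply the same estimate to the partial sums of $v$. It shows that, for every $k\le m$, each cross-section of $J_m$ is covered by discs of diameter $3^{-k}$ whose mutual distances are at least $(\sqrt2-1)3^{-k}$. This also holds for $k>m$, with discs centered at the points of the cross-section. Thus the cross-sections are uniformly porous. Since the slopes of the strands are bounded, so are the knots.

The framing rotates at a bounded rate, so its twist is $O(4^m)$. Its self-linking number is the sum, over $0<l<n$, of the winding numbers about $0$ of the loops
\[
[0,2\pi n]\ni t\longmapsto e^{it}\bigl(v(t)-v(t+2\pi l)\bigr).
\]
The first term in \eqref{difference} dominates the others, so this winding number is $n+n/4^{k(l)}$. The sum is at least $n(n-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knotting}]
We have to form the connected sums within a tame family. For $|t|\le1$ and $0<l<n$, each term in \eqref{difference} has non-negative real part, because $t+2\pi l$ is at distance at least $2\pi-1$ from $2\pi4^k\mathbb Z$ when $k\ge k(l)$. The real part of the first term is at least $(\cos\frac14-\sin\frac14)3^{-m}$.

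Take a bump function $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. On the single arc $|t|\le1$, replace $v$ by $(1-\chi)v+2\chi$. This only increases ${\rm Re}\,v$ on that arc, so the change is an isotopy which keeps the strands $3^{-m}/C$ apart. The modified knot lies in $\{|z|\le2\}$ and contains the arc $z=2e^{it}$, $|t|\le1/2$, which does not depend on $m$.

For each $i$, place a copy of this configuration in a fixed small ball in $\Sigma\setminus L$, preserving the orientation, with the balls mutually disjoint. Join the middle of the fixed arc to $L_i$ by a fixed band which leaves $\{|z|\le2\}$ radially, does not return to it, and crosses the boundary of the ball once. The bands are taken disjoint from each other and from the other balls. The resulting link is $L\#J_m$.

We have added only a bounded number of arcs of bounded geometry, and a finite union of uniformly porous sets is uniformly porous. So these links form a tame family, and
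\[
\frac{\ell_i}{\tau(L\#J_m)}\le C\,4^m\,3^m=C\,12^m.
\]
Extend the framing of Lemma \ref{solenoid} over the rest of the $i$-th component in a way independent of $m$. It has twist $O(4^m)$, and it exceeds $\varphi$ by at least $4^m(4^m-1)-C$. Therefore
\[
\Tw_i(\varphi)\le-16^m+C\,4^m.
\]
For large $m$ this implies \eqref{twist}, and Theorem \ref{quantitative} applies.
\end{proof}

\subsection{Homotopy types and intersection forms}

\begin{proof}[Proof of Theorem \ref{realization}]
We may assume that $Z$ has a single vertex. Attach to the hyperbolic ball one oriented 1-handle for each edge. By Theorem \ref{main}\,(1), the resulting manifold $\ol X_1$ has an anti self-dual Poincar\'e-Einstein metric. Represent the attaching maps of the 2-cells by the components of a link $L\subset\partial\ol X_1$. Then $\ol X_1(L,\varphi)\simeq Z$ for every framing $\varphi$.

Let $C_*$ be the cellular chain complex of $Z$, and draw a Kirby diagram with dotted circles for the 1-handles. The intersection form is the restriction of the linking matrix of $(L,\varphi)$ to $H_2(Z;\mathbb Z)=\ker(C_2\to C_1)$; see \cite{GS}. By adding clasps between distinct components of $L$ and changing the framings, we can make the linking matrix any symmetric integral matrix. This does not change the homotopy classes of the components. The kernel is a direct summand of $C_2$, since the image in $C_1$ is free. So we can arrange that the intersection form is $Q$.

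Replacing $L$ by $L\#J_m$ changes neither the homotopy classes nor the linking matrix. The assertion now follows from Theorem \ref{knotting}.
\end{proof}

\subsection{Further consequences}\label{consequences}

\begin{cor}
Every finite connected $2$-complex is homotopy equivalent to infinitely many anti self-dual Poincar\'e-Einstein $4$-manifolds whose boundaries are pairwise non-homeomorphic hyperbolic $3$-manifolds. In particular, there are infinitely many contractible ones.
\end{cor}
\begin{proof}
Take $\ol X_1$ and $L$ as above, adding a cancelling pair of cells if $L$ is empty. By Myers \cite{My}, $L$ is homotopic to a link whose complement has a complete hyperbolic metric of finite volume. We use this link and let all the framings tend to $-\infty$. Theorem \ref{main}\,(2) then applies. By Thurston's Dehn surgery theorem \cite{Th}, the boundaries are eventually hyperbolic, and their volumes converge strictly from below to the volume of the link complement. Hence infinitely many of them are distinct.
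\end{proof}

\begin{cor}
Every countable connected $2$-complex is homotopy equivalent to a complete anti self-dual Einstein $4$-manifold of negative scalar curvature. In particular, every countable group is the fundamental group of such a manifold.
\end{cor}
\begin{proof}
We may assume that the complex is infinite and is an increasing union of finite complexes $Z_i$, where $Z_0$ is a point and $Z_{i+1}$ is obtained by attaching one cell of dimension 1 or 2. We construct handlebodies $\ol X_i\simeq Z_i$ with metrics $g_i$ inductively by Theorem \ref{main}. This is possible because every loop in a 4-dimensional handlebody with handles of index at most 2 can be homotoped into its boundary.

At the $i$-th step, let $\Omega_i\subset X_i$ be the complement of an open collar. We take the collar so thin that $\Omega_i$ contains the 1-neighborhood of $\Omega_{i-1}$ with respect to $g_i$. We choose the subsequent metrics so close to their predecessors, in $C^k$ with $k\to\infty$, that they converge smoothly on each $\Omega_i$ to a metric $g\ge g_i/4$. Then $g$ is an anti self-dual Einstein metric on $\bigcup\Omega_i$, which is homotopy equivalent to $\bigcup Z_i$. A divergent path crosses infinitely many of the regions $\Omega_i\setminus\Omega_{i-1}$, and each crossing has length at least $1/2$. So $g$ is complete.
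\end{proof}

Finally, we return to ambient metrics. Suppose that a spin 4-manifold carries an anti self-dual Einstein metric with a two-sided real analytic conformal infinity $\Sigma$, and let $\mathbb S'$ be the spinor bundle whose projectivization is the twistor space. By \cite[Theorem 1.2 and \S6]{Ma}, the complement of the zero section of $\mathbb S'$ carries a neutral hyperk\"ahler ambient metric for the twistor CR manifold $\mathbb P(\mathbb S')|_\Sigma$. The associated smooth Cheng--Yau metric is a Lorentzian K\"ahler-Einstein metric away from this hypersurface.

\begin{cor}
Every finitely presented group is the fundamental group of a compact complex $3$-manifold with boundary, whose boundary is a twistor CR manifold and over the whole of which there is a hyperk\"ahler ambient metric. Its interior carries a Lorentzian K\"ahler-Einstein metric of Cheng--Yau type.
\end{cor}
\begin{proof}
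Apply Theorem \ref{main} to a presentation of the group, choosing all the framings in the Kirby diagram to be even. Then $\ol X$ is spin, and the metric extends analytically across $\Sigma$. The result just quoted applies to $\mathbb P(\mathbb S')|_{\ol X}$, which is a $\mathbb P^1$-bundle over $\ol X$ and so has the same fundamental group.
\end{proof}

\end{document}
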